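\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\mathfrak{w}}
\newcommand{\am}{\mathfrak{a}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Wr}{Wr}

\title{The quasinormal mode expansion for the Kerr black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Leaver's spectral decomposition for rotating Kerr black holes in the full subextremal range. For the Teukolsky equation of any spin, each azimuthal mode of a solution with smooth compactly supported data is equal, after a finite time, to a convergent series of quasinormal modes and branch cut integrals, summed in groups. The convergence is uniform up to the event horizon and null infinity. The main step is to show that high frequency quasinormal modes avoid the branch points of the spheroidal eigenvalues, except in a thin neighborhood of the negative imaginary axis.
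\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Ringdown on black hole spacetimes}

A perturbed black hole emits a prompt signal, then rings at its quasinormal frequencies, and finally settles down at an inverse polynomial rate. The standard explanation is due to Leaver \cite{Lea}. One writes the wave as an inverse Laplace transform and closes the contour in the lower half-plane. Poles produce the quasinormal modes (QNMs), and a cut along the negative imaginary axis produces the tail. The large arcs produce the prompt signal, and their contribution should vanish after a finite time. From then on the wave should be \emph{exactly} a sum of QNMs plus a branch cut integral. This picture underlies the modelling of gravitational wave ringdown. Its validity depends on the resolvent arbitrarily deep in the lower half-plane.

QNMs were defined rigorously for Schwarzschild in \cite{BM,SZ}. For scalar waves on Kerr they were defined by Stucker \cite{Stu} and Gajic--Warnick \cite{GW}. Stucker also proved a high energy gap and excluded accumulation at zero. He pointed to a resonance expansion with an additional tail term as a way of reconciling QNMs with Price's law, which is proved in \cite{Hin} and, for the Teukolsky equation, in \cite{MZ,Mil}. Finster and Smoller \cite{FS} represent each azimuthal mode of a Teukolsky field by an integral over real frequencies.

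With a positive cosmological constant there is no cut, and resonance expansions are known \cite{BH,Dy1,Dy2,Vas,PV}. They are asymptotic as $t\to\infty$ and involve only a horizontal strip of frequencies. Convergence of the full mode sum was proved by Beyer \cite{Bey} for the explicitly solvable P\"oschl--Teller model. For Schwarzschild, the QNMs in a small sector below the real axis are described in \cite{HZ,Stu2}.

The convergence question has recently received much attention in physics, see \cite{ACW} for Schwarzschild and \cite{AW,CKB,Osh,Su} for Kerr. Closest to our result are the works of Arnaudo--Withers \cite{AW} and Ciattaglia--Kuntz--Barausse \cite{CKB}, which predict when the Kerr overtone sums converge. The analysis in \cite{CKB} uses WKB approximations with numerical checks. It concerns the pole sum at fixed angular indices and leaves aside the rest of the frequency integral. To our knowledge, Leaver's decomposition has not previously been proved for any rotating Kerr black hole.

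\subsection{Convergence of the mode expansion}
\label{s:main}

Let $0<a<M$ and $\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-)$. Negative $a$ is covered by reversing the azimuthal angle. We use the tortoise coordinate
\begin{equation}\label{tortoise}
x=r+\alpha\log(r-r_+)-(\alpha-2M)\log(r-r_-)+\mathrm{const},\qquad \alpha=\frac{r_+^2+a^2}{r_+-r_-},
\end{equation}
with the real constant chosen so that $\Re x=0$ at $r=\pm ia$.

Fix a spin $s\in\frac12\Z$ and an azimuthal number $m\in s+\Z$. The Teukolsky equation \cite{Teu} for the field $\Delta^{-s/2}u(t,r,\theta)e^{im\varphi}$ is $P(i\partial_t)u=f$, where, with $K=(r^2+a^2)\sigma-am$,
\begin{align*}
P(\sigma)&=-\partial_r\Delta\partial_r-\frac{(K-is(r-M))^2}{\Delta}-4is\sigma r-2am\sigma+A(\sigma),\\
A(\sigma)&=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+\frac{(m+s\cos\theta)^2}{\sin^2\theta}+a^2\sigma^2\sin^2\theta+2as\sigma\cos\theta .
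\end{align*}
The cases $|s|=0,1,2$ describe scalar, electromagnetic and gravitational perturbations. Smoothness in $\theta$ is understood in the sense of spin-weighted functions. Put $\wt=\Delta^{s/2}(r^2+a^2)^{1/2}$. Up to a phase, the limits of $\wt u$ as $x\to\pm\infty$ with $t-|x|$ fixed are the radiation fields at null infinity and at the horizon.

Separated solutions are parametrized by the curve
\[
X=\{(\sigma,\lambda)\in\C^2 : \lambda \text{ is an eigenvalue of } A(\sigma)\}.
\]
At an algebraically simple eigenvalue we write $\Pi$ for the spectral projection. Let $G(\sigma,\lambda)$ be the outgoing Green operator of the radial equation, which is obtained by replacing $A(\sigma)$ with $\lambda$. A \emph{quasinormal mode} is a point $p=(\sigma_p,\lambda_p)\in X$, with $\sigma_p\ne0$ and $\arg\sigma_p\in[-\frac\pi2,\frac{3\pi}2)$, at which the radial Wronskian vanishes. See Section \ref{s:green} for details.

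Let $\hat f(\sigma)=\int e^{i\sigma t}f\,dt$. The contribution of the QNM $p$ is
\[
u_p=-i\operatorname*{Res}_{\sigma=\sigma_p}\ e^{-i\sigma t}\sum_{\lambda\text{ near }\lambda_p}G(\sigma,\lambda)\Pi\hat f(\sigma),
\]
where the sum is over eigenvalues of $A(\sigma)$. This is a solution of the homogeneous equation, of the form $e^{-i\sigma_pt}$ times a polynomial in $t$.

The eigenvalues of $A(0)$ are $\lambda_\ell=\ell(\ell+1)-s^2$, with $\ell\in\max(|m|,|s|)+\mathbb N_0$. We continue $\lambda_\ell$ and its projection $\Pi_\ell$ down the negative imaginary axis. The path passes to the left, by small semicircles, of any multiple eigenvalue and of any pole of $G$ on either side of the cut. Let $\mathcal H_Y$ be the contour which follows this path upwards from $Ye^{3\pi i/2}$, circles $0$ clockwise, and returns to $Ye^{-i\pi/2}$. The branch cut contribution down to depth $Y$ is
\[
b_\ell^{Y}=\frac1{2\pi}\int_{\mathcal H_Y}e^{-i\sigma t}\,G(\sigma,\lambda_\ell(\sigma))\Pi_\ell(\sigma)\hat f(\sigma)\,d\sigma .
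\]
By Lemma \ref{l:low}, it does not depend on the radius of the small circle.

\begin{thm}\label{t:main}
For every $0<a<M$ there is a constant $T=T(M,a)$ with the following property. For all $s,m$ there is $\gamma>0$, and for all large $R$ there are
\begin{itemize}
\item a finite set $\mathcal Q_R$ of QNMs, such that $\mathcal Q_R\subset\mathcal Q_{4R}$ and every QNM belongs to $\mathcal Q_R$ for all sufficiently large $R$,
\item a number $L_R$ comparable to $R$, and depths $Y_{R,\ell}\in[R,2R]$ for $\ell\le L_R$,
\end{itemize}
for which the following holds. Let $f$ be smooth and compactly supported in $\{r>r_+,\ t\le-|x|\}$, and let $u$ be the forward solution of $P(i\partial_t)u=f$. Then
\[
u=\lim_{R\to\infty}\Bigl(\sum_{p\in\mathcal Q_R}u_p+\sum_{\ell\le L_R}b_\ell^{Y_{R,\ell}}\Bigr)\qquad\text{in}\quad\{t\ge|x|+T\}.
\]
More precisely, for all $j,N$ there is $C_{j,N}$ such that, throughout this region,
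\begin{equation}\label{error}
\Bigl|\wt\,\partial_t^j\Bigl(u-\sum_{p\in\mathcal Q_R}u_p-\sum_{\ell\le L_R}b_\ell^{Y_{R,\ell}}\Bigr)\Bigr|\le C_{j,N}R^{-N}e^{\gamma(t-|x|)}.
\end{equation}
In particular, the expansion holds for the radiation fields at null infinity and at the event horizon.
\end{thm}

\begin{rmk}
A time translation puts any compactly supported source into $\{t\le-|x|\}$. The Cauchy problem with smooth data of compact support in the exterior reduces to the forced problem by a cutoff in time. Since $T$ is independent of $m$, a solution without symmetry is recovered in the same region by summing the expansions of its azimuthal modes. For $s=0$, the operator $G\Pi$ is the angular projection of the resolvent continued in \cite{Stu}, so the frequencies which contribute are QNMs in the sense of that paper.
\end{rmk}

\begin{rmk}
For a source at $(t',x')$ the condition reads $t-t'\ge|x|+|x'|+T$. Up to the additive constant, this is the threshold predicted in \cite{CKB}, whose oblate bounce radius is our $x=0$. We do not determine the best $T$. The modes and the cut are summed together and in groups, and we claim neither absolute convergence nor convergence of the two parts separately. Estimate \eqref{error} gives convergence locally uniformly in $t-|x|$. It is not a decay estimate.
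\end{rmk}

\subsection{Quasinormal modes and spheroidal branch points}

In spherical symmetry the angular eigenvalues are constants, and each multipole can be treated by itself. For $a\neq0$, the operator $A(\sigma)$ is far from self-adjoint and its eigenvalues are permuted at branch points. The resulting angular cuts cancel in the sum over $\ell$, see \cite[Appendix A]{CKO}. However, an arc of radius $R$ now couples a number of multipoles comparable to $R$, and a minimum modulus argument applied to all of them at once loses a factor $e^{CR^2}$. The factor $e^{-i\sigma t}$ can compensate only $e^{C|\Im\sigma|}$.

We overcome this by showing that the radial and the angular singularities occur in different places. Set
\[
g(d)=d\,\bigl(0.43+0.06\log(1/d)\bigr),\qquad g(0)=0 .
\]
This function is increasing on $[0,2.5]$, with $g(2.5)<1$, and $g(d)<d/2$ for $d\ge\frac13$.

\begin{thm}\label{t:avoid}
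Fix $s,m$, and let $(\sigma,\lambda)$ be a QNM with $|\sigma|$ sufficiently large.
\begin{enumerate}
\item If $|\sigma|^{-3/4}\le d\le2.5$ and $|\Re\sigma|\ge g(d)|\sigma|$, then $|\lambda|>d\,a^2|\sigma|^2$.
\item If $|\Re\sigma|\ge|\sigma|^{1/4}\log|\sigma|$, then $\lambda$ is an algebraically simple eigenvalue of $A(\sigma)$.
\end{enumerate}
\end{thm}

The first part follows from complex scaling in $x$ by angles arbitrarily close to $\frac\pi2$. The radial potential is the derivative of a function with values in a strip, and the Schwarz--Pick lemma bounds it with a constant valid for all $a<M$. For the second part, we prove a quantization condition for the spheroidal eigenvalues outside the region excluded by the first part. The numerical constants matter, because they make the two regions cover everything in the full subextremal range.

Theorem \ref{t:main} is then proved by deforming the contour on $X$ rather than in the $\sigma$-plane. Where $X$ may branch there are no QNMs. There we use a common arc and sum over the sheets by a Cauchy integral in $\lambda$, a device used by Dyatlov \cite{Dy1} on Kerr--de Sitter. Where QNMs occur the sheets are separate, and each receives its own detour. The two regions meet where $\sigma$ is nearly imaginary and $\lambda/\sigma^2$ is small. Only about $R^{1/4}$ sheets need to be treated together there, which is few enough for a determinant estimate.

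\subsection{Outline of the paper}
\begin{itemize}
\item In Section \ref{s:prelim} we set up the separation of variables and collect some classical tools.
\item In Section \ref{s:radial} we study the radial equation. The main result is the mode-free region of Proposition \ref{p:free}.
\item In Section \ref{s:angular} we study the spheroidal eigenvalues and prove Theorem \ref{t:avoid}. The main result is Proposition \ref{p:regular}.
\item In Section \ref{s:contour} we construct the contours and prove Theorem \ref{t:main}.
\end{itemize}

\section{Preliminaries}
\label{s:prelim}

Throughout, $R$ is a large parameter and
\[
\beta=\frac{\lambda}{a^2\sigma^2},\qquad \eps=\arg\sigma+\frac\pi2,\qquad k=ia\sigma=|k|e^{i\eps},\qquad d_0=R^{-3/4}.
\]
Thus $\eps$ is the angle from the negative imaginary axis. The constants $C,c>0$ depend only on $M$ and $a$. The symbols $O(\cdot)$ and $o(\cdot)$, and the meaning of ``large $R$'', may also depend on $m,s,f$.

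The substitution $(\sigma,\lambda,m,\theta)\mapsto(-\bar\sigma,\bar\lambda,-m,\pi-\theta)$ conjugates both separated equations. We may therefore concentrate on $\Re\sigma\ge0$. The angular equation is also conjugated by $(\sigma,\lambda)\mapsto(\bar\sigma,\bar\lambda)$.

\subsection{Separation of variables}
\label{s:green}

After multiplying the unknown by $(r^2+a^2)^{1/2}$, the homogeneous radial equation becomes
\begin{equation}\label{radial}
\partial_x^2v+(\sigma^2Q-V_0)v=0,\qquad Q=1-a^2\beta V+Q_1,\qquad V=\frac{\Delta}{(r^2+a^2)^2}.
\end{equation}
Here $V_0=(r^2+a^2)^{-1/2}\partial_x^2(r^2+a^2)^{1/2}$. The function $(r^2+a^2)^2Q_1$ is a cubic polynomial in $r$ with leading coefficient $2is/\sigma$, and all its coefficients are $O(|\sigma|^{-1})$ for large $\sigma$. At the horizon $\sigma^2Q=\omega^2$, where
\[
\omega=\sigma-\frac{am}{r_+^2+a^2}-\frac{is}{2\alpha}.
\]

Let $v_H\sim e^{-i\omega x}$ be the Frobenius solution at $r_+$. Then $v_H/\Gamma(1-2i\alpha\omega)$ is entire in $(\sigma,\lambda)$. Let $v_\infty\sim x^{-s}e^{i\sigma x}$ be the solution which decays at infinity for $\Im\sigma>0$. It is continued in $\sigma$ by rotating the direction in which $r\to\infty$. Put $\Wr=v_H'v_\infty-v_Hv_\infty'$. The QNMs are the zeros of $\Wr/\Gamma(1-2i\alpha\omega)$ on $X$, and
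\begin{equation}\label{green}
G(\sigma,\lambda)h(r)=\frac1{\Wr}\int_{r_+}^\infty\frac{v_H(\min(x,x'))\,v_\infty(\max(x,x'))}{(r^2+a^2)^{1/2}(r'^2+a^2)^{1/2}}\,h(r')\,dr' .
\end{equation}
At large frequencies we remove the poles of $v_H$ by working with
\[
W=(1-e^{-4\pi\alpha\omega})\Wr .
\]
We measure functions in $\mathcal B=L^\infty(\R_x;L^2(\sin\theta\,d\theta))$ and put
\[
U(\sigma)=\wt e^{-i\sigma|x|}\hat u(\sigma),\qquad F(\sigma,\lambda)=\wt e^{-i\sigma|x|}G(\sigma,\lambda)\hat f(\sigma).
\]

We need one standard fact about the evolution, see \cite{ZK,Mac}. Use a compactified radial coordinate, a horizon-regular azimuthal angle, and a hyperboloidal time differing from $\tau=t-|x|$ by a bounded function. Then the equation for $\wt u$ is a stationary wave equation with smooth coefficients on a compact spatial slice, and both boundaries are outflow boundaries. The basic energy estimate gives a bound $O(e^{(\gamma-1)\tau})$ for some $\gamma=\gamma(m,s)$, which we take large. Since $\partial_t$ and $A(i\partial_t)$ commute with the equation, Sobolev embedding in the radial variable yields
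\begin{equation}\label{line}
\wt u=\frac1{2\pi}\int_{\Im\sigma=\gamma}e^{-i\sigma\tau}U(\sigma)\,d\sigma,\qquad \|A(\sigma)^nU(\sigma)\|_{\mathcal B}=O(|\sigma|^{-\infty})\quad\text{on }\Im\sigma=\gamma,
\end{equation}
for every $n$. The energy estimate also excludes QNMs with $\Im\sigma\ge\gamma$. In this half-plane, $\Pi\hat u$ solves the inhomogeneous radial equation and decays at both ends. Hence $\Pi U=\Pi F$ there.

Pairing the angular equation with an eigenfunction shows that, on $X$ and for $|\sigma|$ comparable to $R$,
\begin{equation}\label{range}
\beta=\tau_1-\tau_2e^{-2i\eps}+O(R^{-1})\qquad\text{for some }\tau_1\in[0,1],\ \tau_2\ge0 .
\end{equation}

\subsection{Liouville--Green approximation}

We use the following form of \cite[Chapter 6]{Olv}. Consider $w''=(Z+Z_0)w$ along a path on which $Z\neq0$, and let
\[
\mathcal E=\int\bigl|Z^{-1/4}(Z^{-1/4})''-Z_0Z^{-1/2}\bigr|\,|dz| .
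\]
The pair $(Z^{1/4}w,\,Z^{-1/2}(Z^{1/4}w)')$ grows along the path by at most the factor
\begin{equation}\label{growth}
C\exp\Bigl(\mathcal E+\int|\Re(Z^{1/2}dz)|\Bigr).
\end{equation}
The path is called \emph{progressive} if $\Re\int Z^{1/2}dz$ is monotone along it. In this case there are solutions $Z^{-1/4}\exp(\pm\int Z^{1/2}dz)(1+O(e^{\mathcal E}-1))$, with corresponding formulas for their derivatives.

\subsection{Minimum modulus estimates}

The first part of the next lemma is classical \cite[Chapter I]{Lev}. The second is a simple variant of the estimates of Hayman \cite{Hay}. It will spare us any analysis of trapping.

\begin{lemma}\label{l:min}
Let $\phi$ be holomorphic on a domain containing compact sets $K_0,K_1$. Suppose that $|\phi|\le e^{N}$ and $\max_{K_0}|\phi|\ge e^{-N}$, with $N\ge1$. The constants below depend only on these sets.
\begin{enumerate}
\item The function $\phi$ has at most $CN$ zeros $z_j$ in a fixed neighborhood of $K_1$, and $|\phi(z)|\ge e^{-CN}\prod_j\min(1,|z-z_j|)$ on $K_1$. For each $\delta>0$, we have $|\phi|\ge e^{-C_\delta N}$ on $K_1$ outside discs of total radius $\delta$.
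\item If the domain is the unit disc, there is $\rho\in(\frac18,\frac14)$, depending only on $\phi$, with the following property. Let $H$ be a Banach space valued holomorphic function near the closed lower half-disc, with $\|H\|\le e^N$ on that half-disc. If $\|H/\phi\|\le B$ on the real diameter, where $B\ge e^{-N}$, then
\[
\|H(z)/\phi(z)\|\le Be^{CN|\Im z|}\qquad\text{for }|z|=\rho,\ \Im z\le0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Jensen's formula, Harnack's inequality and Cartan's lemma. For (2), choose $\rho_1\in(\frac12,\frac34)$ with $|\phi|\ge e^{-CN}$ on $|z|=\rho_1$. Let $z_j$ be the zeros in the open lower half-disc of radius $\rho_1$, and put $b=\prod(z-z_j)/(z-\bar z_j)$. Then $bH/\phi$ is holomorphic on the closed half-disc. The harmonic measure of its arc is at most $C|\Im z|$ for $|z|\le\frac14$, so the two constants theorem gives $\|bH/\phi\|\le Be^{CN|\Im z|}$ there.

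With $y=|\Im z|$ and $y_j=|\Im z_j|$, we have
\[
-\log|b|=\tfrac12\sum_j\log\bigl(1+4yy_j/|z-z_j|^2\bigr).
\]
Let $|z|=\rho$ and $\delta_j=|\rho-|z_j||$. Treating $y\le y_j/2$ and $y\ge y_j/2$ separately, we bound the $j$-th term by $y$ times
\[
\frac{2y_j}{\max(\delta_j,y_j/2)^2}+\frac1{y_j}\log\Bigl(1+\frac{2y_j^2}{\delta_j^2}\Bigr).
\]
The integral of this expression in $\rho$ is bounded by an absolute constant. Hence $-\log|b|\le CNy$ on some semicircle of radius $\rho\in(\frac18,\frac14)$.
\end{proof}

\section{Estimates for the radial equation}
\label{s:radial}

Except in Section \ref{s:low}, we assume that
\begin{equation}\label{region}
R/4\le|\sigma|\le4R,\qquad -\tfrac12\le\eps\le\tfrac\pi2+\tfrac12,\qquad|\lambda|\le2C_0R^2,
\end{equation}
where $C_0=C_0(M,a)$ is fixed in Lemma \ref{l:large}. The main result of this section is the following.

\begin{prop}\label{p:free}
Let $d_0/10\le d\le2.5$. If $|\beta|\le1.004\,d$ and $\sin\eps\ge g(d)$, then $\bigl|\log|W|\bigr|\le CRd$.
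\end{prop}

\subsection{Exponential upper bounds}

\begin{lemma}\label{l:upper}
We have $|W|\le e^{CR}$. If $\Im\sigma\le\gamma$, then $\|WF\|_{\mathcal B}\le e^{CR}$.
\end{lemma}

\begin{proof}
Near the horizon, $\sigma^2Q-V_0=\omega^2-\sum_{j\ge1}Z_je^{jx/\alpha}$ with $|Z_j|\le C^jR^2$. The coefficients of $v_H=e^{-i\omega x}\sum v_ne^{nx/\alpha}$ satisfy $n(n-2i\alpha\omega)v_n=\alpha^2\sum Z_jv_{n-j}$. If $\dist(2i\alpha\omega,\Z)\ge\frac14$, induction gives
\[
|v_n|\le(2C)^n\prod_{j\ge1}\max\Bigl(1,\frac{CR}j\Bigr)\max\Bigl(1,\frac{CR}{|j-2i\alpha\omega|}\Bigr)\le(2C)^ne^{C'R}.
\]
By the maximum principle in $\sigma$, such a bound holds for $(1-e^{-4\pi\alpha\omega})v_n$ without restriction on $\omega$. Thus $v=(1-e^{-4\pi\alpha\omega})v_H$ satisfies
\begin{equation}\label{vbound}
\Delta^{s/2}(|v|+|v'|)\le e^{CR}e^{-|x|\Im\sigma}
\end{equation}
for $x\le-x_1$, where $x_1=x_1(M,a)$.

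Increase $x_1$ so that $|Q-1|\le\frac1{100}$ on the sector $|\arg(x-x_1)|\le\frac{3\pi}4$. From each real $x\ge x_1$, the ray with direction $\frac1{10}-\arg\sigma$ is progressive. Along it, $\sigma(\sqrt Q-1)-is/x$ has integral of modulus at most $CR$. Hence $v_\infty$ satisfies \eqref{vbound} for $x\ge x_1$.

On real intervals we compare with $v''+\sigma^2v=0$. Gr\"onwall's inequality gives the growth rate $|\Im\sigma|+CRV+O(1)$, and $V$ is integrable on $\R$. This bounds $W$. For $\Im\sigma\le\gamma$, it also extends both versions of \eqref{vbound} to any fixed compact interval, with a constant in the exponent which is independent of the interval. The support condition gives $|\hat f(\sigma,x')|=O(e^{|x'|\Im\sigma})$ for $\Im\sigma\le\gamma$. Inserting these bounds in \eqref{green} proves the lemma.
\end{proof}

\subsection{The inverse of the tortoise coordinate}

\begin{lemma}\label{l:pick}
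The function $r(x)$ extends holomorphically to $\Omega=\C\setminus\{iy:y\in\R,\ |y|\ge2\pi M\}$ and omits $\pm ia$ there. For $x=\pm|x|e^{i\psi}$ with $|\psi|<\frac\pi2$,
\begin{equation}\label{pick}
a^2|V(x)|\le\frac{3}{8\pi\cos\psi}.
\end{equation}
There is a set $\Sigma\subset i\R\setminus\Omega$, contained in finitely many translates of $2\pi i\alpha\Z$, such that $|r(x)\mp ia|^2\ge c\min(1,\dist(x,\Sigma))$ on $\Omega$.
\end{lemma}

\begin{proof}
The solution of $dr/dx=\Delta/(r^2+a^2)$ can be continued as long as it stays away from $\pm ia$. The real part $h(r)$ of \eqref{tortoise} is single valued, and $h(r(x))=\Re x$ along any continuation. Direct calculation gives
\[
\frac{d}{dy}x(iy)=\frac{2My(y^2-a^2)+i(a^2-y^2)^2}{|\Delta|^2},\qquad
\frac{d}{d\psi}h(ae^{i\psi})=\frac{a^2\sin\psi\cos\psi}{M-a\cos\psi}.
\]
Hence $h\ge0$ on the imaginary axis and $h\le0$ on the circle $|r|=a$. It follows that $r(x)$ continues from the real axis to $\Re x<0$ with $\Re r>0$, and to $\Re x>0$ with $|r|>a$.

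On the boundary of the first quadrant of the $r$-plane, $\Im x$ equals $0$ on $(r_+,\infty)$. It equals $\pi\alpha\ge2\pi M$ on $(r_-,r_+)$ and $2\pi M$ on $(0,r_-)$, and it increases along the imaginary axis. So $r(x)$ continues to $0<\Im x<2\pi M$ with values in this quadrant. Together with the conjugate statement, this gives the extension to $\Omega$, with values in $\{\Re r>0\}\cup\{|r|>a\}$.

On this set the argument of $(r-ia)/(r+ia)$ lies in $(-\pi,\frac\pi2)$. Therefore
\[
\Theta=\frac1{2ia}\log\frac{r-ia}{r+ia}
\]
maps $\Omega$ into a strip of width $3\pi/(4a)$, and $d\Theta/dx=V$. Parametrize $\Omega$ by $x=2\pi M\sinh\zeta$ with $|\Im\zeta|<\frac\pi2$. The Schwarz--Pick lemma gives $|d\Theta/d\zeta|\le3/(4a\cos\Im\zeta)$. Since $|\sinh\zeta\cosh\zeta|\ge|\sinh\Re\zeta|$, we have $|\cosh\zeta|\cos\Im\zeta\ge|\Re x|/|x|=\cos\psi$. With $a<M$, this proves \eqref{pick}.

Finally, $\pm ia$ are nondegenerate critical points of $x(r)$. Suppose that $\Re x\neq0$ and that $r(x)$ is close to one of them. Then $x$ is within $C|r\mp ia|^2$ of a point $x_*\in i\R\setminus\Omega$ at which $r$ tends to $\pm ia$ through one of the four local sectors of $\{h\ne0\}$. The equation for $r$ is autonomous. Hence two points $x_*$ belonging to the same sector differ by a period of $r$ on the corresponding half-plane. Letting $\Re x\to\pm\infty$ shows that such periods lie in $2\pi i\alpha\Z$. We take for $\Sigma$ the set of all points $x_*$.
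\end{proof}

\subsection{Lower bounds for the Wronskian}

\begin{proof}[Proof of Proposition \ref{p:free}]
Let $\sin\delta=d/8$, and consider the double cone $x=\pm|x|e^{i\psi}$, $|\psi|\le\frac\pi2-\delta$. We have $Q_1=O((1+|V|)/R)$ and $Rd\to\infty$. So \eqref{pick} gives, on the cone,
\[
|Q-1|\le0.12\,d/\cos\psi\le0.96 .
\]
Put $\xi(x)=\int_0^x\sqrt Q\,dx$. The principal square root satisfies
\begin{equation}\label{sqrt}
|\sqrt{1+\zeta}-1-\zeta/2|=\tfrac12|\sqrt{1+\zeta}-1|^2\le\tfrac12|\zeta|^2 .
\end{equation}
Integrating along the real axis and then along a circular arc, we obtain $|\xi(x)-x|\le\eta|x|$, where
\[
\eta=0.06\,d\Bigl(1+\log\frac{16}d\Bigr)+0.0072\,d^2\Bigl(1+\frac8d\Bigr).
\]
For $d\le2.5$ we have $\sin\delta+\eta\le d(0.428+0.06\log(1/d))<\sin\eps$. We can thus choose $\theta_*\ge0$ with
\[
\tfrac\pi2-\eps<\theta_*<\tfrac\pi2-\delta-\arcsin\eta .
\]
Define a path by $x(0)=0$ and $\xi(x(y))=ye^{i\theta_*}$. The second inequality keeps it inside the cone, so it exists for all $y\in\R$. The first makes it progressive for \eqref{radial}, with $v_H$ and $v_\infty$ decaying at its two ends.

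The error $\mathcal E$ is at most $CR^{-1}\int(|V_0|+|Q''|+|Q'|^2)|dx|$. The integrand is bounded by $C|\Re x|^{-2}$ for $|\Re x|\ge1$. Near $r=\pm ia$ it is bounded by $C|r\mp ia|^{-4}$, because $d|V|\le C$ on the cone. By Lemma \ref{l:pick}, it is therefore at most $C(1+\dist(x,\Sigma)^{-2})$ for $|\Re x|\le1$. The quantity $\Re(e^{-i\theta_*}x)$ increases along the path at a rate comparable to the speed. Also, the path stays at distance at least $cjd$ from the $j$-th point of $\Sigma$, ordered by modulus. Hence
\[
\mathcal E\le\frac CR\Bigl(\frac1d+\sum_{1\le j\le C/d}\frac1{jd}\Bigr)\le\frac{C\log R}{Rd}\to0 .
\]
At the two ends, $\xi=x+(is/\sigma)\log x+c_++o(1)$ and $\xi=(\omega/\sigma)x+c_-+o(1)$. The constants can be computed on the real axis, which gives $|c_\pm|\le Cd$. Evaluating the Liouville--Green approximations at $x=0$, we find that $|\Wr|$ is comparable to $|\sigma e^{i\sigma(c_--c_+)}|$. Finally, $\Re\sigma\to\infty$, so $W/\Wr\to1$.
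\end{proof}

\begin{lemma}\label{l:anchor}
If $(\sigma,\lambda)\in X$ and $\arg\sigma=\frac14$, then $|W|\ge e^{-CR}$.
\end{lemma}

\begin{proof}
On the real axis $0<a^2V<\frac18$. By \eqref{range},
\[
\sigma^2Q=\sigma^2(1-\tau_1a^2V)-\tau_2|\sigma|^2a^2V+O(R).
\]
So $|Q|\ge c$, and $\sigma^2Q$ stays outside a fixed sector around the positive axis. The real $x$-axis is progressive, with $\mathcal E=O(R^{-1})$. We conclude as above, now with $|c_\pm|\le C$.
\end{proof}

\subsection{Low energies}
\label{s:low}

The next lemma is a qualitative form of the familiar low frequency matching, compare \cite{CKO}. For $s=0$, non-accumulation at zero is proved uniformly in $\ell$ in \cite{Stu}.

\begin{lemma}\label{l:low}
For each $\ell$, the function $\Wr/\Gamma(1-2i\alpha\omega)$ does not vanish at $(\sigma,\lambda_\ell(\sigma))$ for small $\sigma\ne0$ with $\arg\sigma\in[-\pi,2\pi]$.
\end{lemma}

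\begin{proof}
Multiplying the radial part of $u$ by $\Delta^{1/2}$, we obtain an equation
\[
\partial_r^2w+\Bigl(\sigma^2+\frac{2is\sigma+4M\sigma^2}r-\frac{\mu^2-1/4}{r^2}+O(r^{-3})\Bigr)w=0,\qquad\mu=\ell+\tfrac12+O(\sigma),
\]
uniformly for small $\sigma$. Without the remainder, the outgoing solution is the Whittaker function $W_{\kappa,\mu}(z)$, with $z=-2i\sigma r$ and $\kappa=-s+2iM\sigma$. As $z\to0$ it behaves like $z^{1/2-\mu}\Gamma(2\mu)/\Gamma(\frac12+\mu-\kappa)$. The coefficient is nonzero, since $\ell\ge|s|$.

On the ray $z>0$, use the weight $|z^{1/2-\mu}(1+z)^{\mu+\kappa-1/2}e^{-z/2}|$. The weighted Volterra kernel for the remainder is then $O(|r'|^{-2})$, uniformly in $\sigma$. By dominated convergence, a nonzero multiple of the outgoing solution tends, as $\sigma\to0$, to the static solution with $u\sim r^{-\ell-1}$.

With $\nu=am/(r_+-r_-)$, the regularized horizon solution tends to a nonzero multiple of
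\[
(r-r_+)^{i\nu-s/2}(r-r_-)^{-i\nu-s/2}\,\frac{{}_2F_1\bigl(-\ell-s,\ell+1-s;1-s+2i\nu;\frac{r_+-r}{r_+-r_-}\bigr)}{\Gamma(1-s+2i\nu)} .
\]
Its coefficient of $r^\ell$ at infinity is a nonzero multiple of $1/(\Gamma(\ell+1-s)\Gamma(\ell+1+2i\nu))\neq0$. The two limits are therefore linearly independent.
\end{proof}

\section{Spheroidal eigenvalues at large complex frequency}
\label{s:angular}

We now show that $X$ is unbranched outside the region of Proposition \ref{p:free}, unless $|\beta|$ is very small. Let $d_1>0$ be a small absolute constant.

\begin{defn}
Let $p=(\sigma,\lambda)\in X$ with $R/2\le|\sigma|\le2R$ and $|\lambda|\le C_0R^2$. We call $p$ a \emph{core point} if $|\beta|\le2.2$ and $\sin\eps\ge g(|\beta|)$. We call $p$ \emph{regular} if one of the following holds:
\begin{enumerate}
\item[(a)] $|\beta|\ge2.1$;
\item[(b)] $d_0/10\le|\beta|\le2.2$, $|\eps|\le\frac\pi2$ and $|\sin\eps|\le g(|\beta|)$;
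\item[(c)] $d_0/10\le|\beta|\le d_1$, $|\eps|\le\frac\pi2$ and $|\sin\eps|\le3g(|\beta|)$.
\end{enumerate}
We put $\vartheta_p=g(\min(|\beta_p|,1))$.
\end{defn}

\begin{prop}\label{p:regular}
There is $c_1=c_1(M,a)>0$ such that, for every regular point $p$, the eigenvalue $\lambda_p$ extends to a simple holomorphic eigenvalue on
\[
D_p=\{|\sigma-\sigma_p|<c_1R\vartheta_p\}.
\]
On this disc, $|\beta-\beta_p|\le|\beta_p|/100$ and $\|\Pi\|\le e^{CR}$. If $|\beta_p|\le d_1$, then at $p$,
\begin{equation}\label{speed}
|\sigma|\,|\nabla_\sigma g(|\beta|)|\le0.245 .
\end{equation}
\end{prop}

\subsection{The angular resolvent}

Let $S_N\sim\theta^{|m+s|}$ and $S_S\sim(\pi-\theta)^{|m-s|}$ be the solutions of $(A(\sigma)-\lambda)S=0$ which are regular at the two poles. Their Wronskian $E(\sigma,\lambda)$ at $\frac\pi2$ is entire. Its zeros in $\lambda$ are the eigenvalues, with their algebraic multiplicities. For $|\sigma|\le4R$ and $|\lambda|\le CR^2$, the Volterra equations at the poles and the formula for the Green function give
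\begin{equation}\label{Eupper}
|E|\le e^{CR},\qquad\|(A(\sigma)-\lambda)^{-1}\|\le e^{CR}/|E| .
\end{equation}
If $|\sigma|\ge R/4$ and $d_0/10\le d\le C$, then
\begin{equation}\label{Elower}
|E|\ge R^{-O(1)}\quad\text{at one of the points }\beta=\pm id .
\end{equation}
Indeed, the Rayleigh quotients on either hemisphere have the form \eqref{range}. For one of the two signs, a line separates them from $\lambda$ by a distance at least $1$. After integration by parts, the numbers $S_N'\bar S_N$ and $-S_S'\bar S_S$ at $\frac\pi2$, multiplied by a common phase, have real parts at least $\|S_N\|^2$ and $\|S_S\|^2$. Here the norms are taken on the respective hemispheres. This gives $|E|\ge2\|S_N\|\|S_S\|\ge R^{-O(1)}$.

\begin{lemma}\label{l:calculus}
Let $R/2\le|\sigma|\le2R$ and $d_0\le d\le2.2$. Let $H(\lambda)\in\mathcal B$ be holomorphic and bounded by $e^{CR}$ on $|\beta|\le1.004\,d$. Let $\mathcal U$ be a set of eigenvalues in $|\beta|\le d$. Suppose that all other eigenvalues in $|\beta|\le1.004\,d$ are simple, with $\|\Pi\|\le e^{CR}$. Then
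\[
\Bigl\|\sum_{\lambda\in\mathcal U}\Pi H(\lambda)\Bigr\|\le e^{C'R}.
\]
At a multiple eigenvalue, $\Pi H$ stands for the residue of $(\lambda-A(\sigma))^{-1}H(\lambda)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:min}(1) to $E$ in the variable $\beta/d$. There are at most $CR$ eigenvalues in the disc, and the resolvent is bounded by $e^{CR}$ on some circle $|\beta|=\rho\in(d,1.004\,d)$. Integrate $(\lambda-A(\sigma))^{-1}H(\lambda)$ over this circle and subtract the residues not belonging to $\mathcal U$.
\end{proof}

\begin{lemma}\label{l:count}
At $\sigma=-iR$ there are $O(Rd_0\log R)$ eigenvalues with $|\beta|\le4d_0$.
\end{lemma}

\begin{proof}
Here $k$ is real, and the part of the angular equation depending on $(\sigma,\lambda)$ is $k^2(\sin^2\theta-\beta+O(R^{-1}))$. Let $|\beta|\le10d_0$. On polar caps of radius $5\sqrt{d_0}$ this coefficient is $O(R^2d_0)$, so $S_N$ and $S_S$ grow by at most $e^{O(Rd_0)}$. Between the caps, the imaginary part of its square root is $O(Rd_0/\sin\theta)$. By \eqref{growth}, $\log|E|\le O(Rd_0\log R)$. Now use \eqref{Elower} and Lemma \ref{l:min}(1).
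\end{proof}

\subsection{Large separation constants}

\begin{lemma}\label{l:large}
Suppose that $|\lambda|>2a^2|\sigma|^2$ and that $|\lambda|$ is large. Then the eigenvalues are simple and are given, one for each $\ell$, by
\begin{equation}\label{BS}
\int_0^\pi\bigl(\lambda-a^2\sigma^2\sin^2\theta-2as\sigma\cos\theta\bigr)^{1/2}d\theta=\pi(\ell+\tfrac12)+o(1).
\end{equation}
There are $c_0,C_0>0$, depending only on $a$, with the following properties. For large $\ell$, the eigenvalue $\lambda_\ell$ is simple and holomorphic on $|\sigma|\le c_0\ell$, where it satisfies $c\ell^2\le|\lambda_\ell|\le C_0(c_0\ell)^2$ and $|\lambda_\ell|\ge3a^2|\sigma|^2$. Set $L_R=4R/c_0$. Over $|\sigma|\le4R$, all eigenvalues other than the $\lambda_\ell$ with $\ell>L_R$ satisfy $|\lambda|\le C_0R^2$.
\end{lemma}

\begin{proof}
Write the integrand as $\kappa\xi'(\theta)$, where $\kappa^2=\lambda-a^2\sigma^2/2$ and
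\[
\xi(\theta)=\int_0^\theta(1+\delta_1\cos2\theta+\delta_2\cos\theta)^{1/2}d\theta,\qquad|\delta_1|\le\tfrac13,\quad\delta_2=O(|\kappa|^{-1}).
\]
Put $\Xi=\xi(\pi)$. On $|\Im\theta|\le\frac12$ we have $|\xi'-1|\le0.31$, so $\xi$ is injective there. If $\delta_2=0$, the function $\xi(\theta_0)-\Xi\theta_0/\pi$ vanishes at $0,\frac\pi2,\pi$, and its derivative on $[0,\pi]$ has modulus at most $0.37$. Its modulus on $[0,\pi]$ is therefore less than $0.3$, also for small $\delta_2$. By Rouch\'e's theorem, the equation $\xi(\theta)=\Xi\theta_0/\pi$ has a solution with $|\theta-\theta_0|<\frac12$.

Thus the segment $[0,\Xi]$ is the image of an arc joining $0$ to $\pi$. On this segment, the Liouville transformation gives the equation
\[
w''+\Bigl(\kappa^2-\frac{(m+s)^2-1/4}{\xi^2}-\frac{(m-s)^2-1/4}{(\Xi-\xi)^2}+O(1)\Bigr)w=0 .
\]
Choose the sign of $\kappa$ so that $\Re(\kappa\Xi)\ge0$. The Bessel approximations at the two ends \cite[Chapter 12]{Olv} show that $E$ is a nonvanishing holomorphic multiple of
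\[
\sin\bigl(\kappa\Xi-\pi\max(|m|,|s|)-\tfrac\pi2\bigr)+O\bigl(|\kappa|^{-1}e^{|\Im\kappa\Xi|}\bigr).
\]
At fixed $\sigma$, the derivative $\partial_\kappa(\kappa\Xi)=\int_0^\pi d\theta/\xi'$ is within $\frac\pi4$ of $\pi$. Rouch\'e's theorem now gives \eqref{BS} and simplicity. The index $\ell$ is constant under continuation in $\sigma$, and $|\kappa|$ is comparable to $\ell$. Continuing to and from $\sigma=0$ proves the remaining statements.
\end{proof}

We denote by $X_R$ the part of $X$ over $|\sigma|<4R$ which remains after removing the sheets $\ell>L_R$. Its total spectral projection $\Pi_R(\sigma)$ is holomorphic. Its discriminant is nonzero at $\sigma=0$, so multiple eigenvalues occur only at isolated points of $X$. Every point of $X$ lies in $X_R$ for large $R$, and can be joined within $X_R$ to a point with $\sigma=Re^{i/4}$. Lemma \ref{l:anchor} therefore shows that the QNMs are isolated in $X$.

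\subsection{A quantization condition}

For bounded $\beta$ we put $z=\cos\theta$ and $w=(1-z^2)^{1/2}S$. The angular equation becomes
\begin{equation}\label{zeq}
w''+\Bigl(k^2q+\frac{2as\sigma z}{z^2-1}+\frac{1-(m+sz)^2}{(z^2-1)^2}\Bigr)w=0,\qquad q=1+\frac{\beta}{z^2-1}.
\end{equation}
For $|\eps|<\frac\pi2$, we work in the strip $|\Re(e^{i\eps}z)|\le\cos\eps$, whose boundary lines pass through $\pm1$. At its upper and lower ends, every solution has limits
\[
\am_\pm(w)=\lim z^{\pm s}e^{\pm ikz}w(z),
\]
with fixed branches of the powers. For the solutions $w_N,w_S$ corresponding to $S_N,S_S$, these limits are holomorphic in $(\sigma,\lambda)$. At an eigenvalue the two solutions are proportional, so
\begin{equation}\label{cross}
\am_+(w_N)\,\am_-(w_S)=\am_-(w_N)\,\am_+(w_S).
\end{equation}
Cross-ratios of this kind are a standard tool in complex WKB analysis, see \cite{Vor}.

We compute $\am_\pm(w_N)$ along the rays $z_\pm=1\pm iye^{-i\eps}$, $y>0$. With the principal branch of $\sqrt q$, a ray is progressive if it avoids the set
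\[
\mathcal C=\{q\le0\}=\{z:z^2=1-\varsigma\beta\text{ for some }0<\varsigma\le1\}.
\]
The function
\[
\nu(\beta)=\Bigl(\Re\sqrt{e^{2i\eps}(1-\beta)}\Bigr)^2=\tfrac12\bigl(|1-\beta|+\Re(e^{2i\eps}(1-\beta))\bigr)
\]
is convex, with $\nu(0)=\cos^2\eps$. Its derivative at $0$ in the direction $\beta$ is $-\cos\eps\,\Re(e^{i\eps}\beta)$. Consequently, $\mathcal C$ lies outside the closed strip if $\Re(e^{i\eps}\beta)<0$, and inside the open strip if $\nu(\beta)<\cos^2\eps$. Let $\mathcal G$ be the open set of pairs $(\eps,\beta)$ satisfying one of these two conditions.

\begin{lemma}\label{l:quant}
Let $|\sigma|$ be comparable to $R$. Suppose that $(\eps,\beta)$ lies in a fixed compact subset of $\mathcal G$, or that
\[
|\eps|\le\tfrac14,\qquad d_0/10\le|\beta|\le d_1,\qquad|\Re(e^{i\eps}\beta)|\ge|\beta|/20 .
\]
Then, on a polydisc around $(\sigma,\beta)$ with radii $cR$ and $c|\beta|$, there is a holomorphic function
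\[
\Psi=k\Phi(\beta)+O(\log R)
\]
which takes values in $\pi\Z$ on $X$. Here $\Re\Phi'<0$ and, as $\beta\to0$,
\[
\Phi=2+o(1),\qquad\Phi'=-\tfrac12\log(1/|\beta|)+O(1),\qquad\Phi''=O(1/|\beta|).
\]
\end{lemma}

\begin{proof}
Let $d=|\beta|$. On both rays, $|q|$ is comparable to $1+d/y$ and $|\arg q|\le\pi-c$. Fix a large number $n$ and put $y_0=n^2/(|k|^2d)$. Rescale $z-1$ by $y_0$ and use $|k|d\to\infty$. On $y\le y_0$, the solution $w_N$ is then asymptotic to a multiple of
\[
\sqrt{z-1}\,J_{|m+s|}\bigl(k\sqrt{2\beta(z-1)}\bigr).
\]
On both rays, the argument of the Bessel function stays at a fixed angle from the real axis. At $y_0$, the growing Liouville--Green solutions therefore have nonzero coefficients of comparable size.

On $y\ge y_0$ we include the first two terms of \eqref{zeq} in $Z$. Then $\mathcal E=O(1/n)+o(1)$. The second term produces the powers $z^{\mp s}$ and otherwise changes the exponent by $O(\log R)$. Hence
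\begin{equation}\label{ratio}
\frac{\am_+(w_N)}{\am_-(w_N)}=e^{ik\Phi+O(\log R)},\qquad\Phi=2-\sum_\pm\int_{z_\pm}(\sqrt q-1)\,dz .
\end{equation}
The substitution $(z,s)\mapsto(-z,-s)$ gives the same formula for $\am_-(w_S)/\am_+(w_S)$. We define $e^{2i\Psi}$ as the product of the two ratios, so that \eqref{cross} says $\Psi\in\pi\Z$.

Deforming the contours in the two cases defining $\mathcal G$, and using that $q$ is even, we obtain respectively
\[
\Phi=\int_{-1}^1\sqrt q\,dz,\qquad\Phi=2-2\int_1^\infty(\sqrt q-1)\,dz .
\]
Thus $\Phi'=-\int_Iq^{-1/2}|z^2-1|^{-1}dz$, with $I=(0,1)$ or $I=(1,\infty)$. This has negative real part. Splitting the integrals at $|z-1|=|\beta|$ gives the stated behavior as $\beta\to0$.
\end{proof}

Lemma \ref{l:quant} omits a sector of small $\beta$. We show that the relevant part of this sector contains no eigenvalues.

\begin{lemma}\label{l:exclude}
Let $|\sigma|$ be comparable to $R$, and let $\beta=ide^{-i\eps-i\chi}$ with $d_0/10\le d\le\frac13$, $|\chi|\le0.1$ and $0\le\eps\le\frac\pi2$. Suppose that $\sin\eps\le g(d)$, or that $d\le d_1$ and $\sin\eps\le3g(d)$. Then $\lambda$ is not an eigenvalue.
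\end{lemma}

\begin{proof}
We have $\sin\eps\le\frac16$. On the two rays $q=1+\zeta_\pm$, where
\[
\zeta_\pm=\pm\frac{de^{-i\chi}}{y\,(2\pm iye^{-i\eps})}.
\]
The upper ray is uniformly progressive, so $\am_+(w_N)$ has the same asymptotics as before.

On the lower ray we need only an upper bound. For $y\notin[d/4,d]$ we have $|\zeta_-|\ge1.9$ or $|\zeta_-|\le0.6$, and \eqref{growth} applies. On $[d/4,d]$ we rescale $y$ by $d$. The large parameter is then $|k|d$, and the coefficient belongs to a compact family of continuous functions. Freezing it on short subintervals bounds the growth by $\exp(|k|\int\Re\sqrt q\,dy+o(|k|d))$. Altogether,
\[
\Bigl|\frac{\am_-(w_N)}{\am_+(w_N)}\Bigr|\le e^{|k|(2\sin\eps-J+o(d))},\qquad J=\int_0^\infty\Re\bigl(\sqrt{1+\zeta_+}-\sqrt{1+\zeta_-}\bigr)dy .
\]
The same bound holds for $\am_+(w_S)/\am_-(w_S)$. To contradict \eqref{cross}, it suffices to show that $J\ge2\sin\eps+0.05\,d$.

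On $y\ge d/2$ we use \eqref{sqrt} and $|\zeta_\pm|\le d/(2y\cos\eps)$. This part of $J$ is at least
\[
\frac d4\,\Re\Bigl(e^{-i\chi}\log\Bigl(1+\frac{16e^{2i\eps}}{d^2}\Bigr)\Bigr)-\frac{d}{2\cos^2\eps}\ \ge\ d\,\bigl(0.16+0.49\log(1/d)\bigr).
\]
On $y\le d/2\le\frac16$ we have $|\arg(\pm\zeta_\pm)|\le0.184$ and $\frac6{13}\le y|\zeta_\pm|/d\le\frac6{11}$. Therefore
\begin{align*}
\Re\sqrt{1+\zeta_+}&\ge\Re\sqrt{\zeta_+}\ge0.676\sqrt{d/y},\\
\Re\sqrt{1+\zeta_-}&\le1+\Re\sqrt{\zeta_-}\le1+0.068\sqrt{d/y}.
\end{align*}
This part of $J$ is at least $(0.608\sqrt2-\frac12)d\ge0.35\,d$. Hence $J\ge d(0.51+0.49\log(1/d))$. This exceeds $2g(d)+0.05\,d$ for $d\le\frac13$, and it exceeds $6g(d)+0.05\,d$ for $d\le e^{-17}$.
\end{proof}

\subsection{Regular points}

\begin{proof}[Proof of Proposition \ref{p:regular}]
We first check that Lemma \ref{l:quant} applies in cases (b) and (c). By symmetry we may take $\eps\ge0$. Write $\beta=i|\beta|e^{-i\eps-i\chi}$. By \eqref{range}, $|\chi|\le\frac\pi2+o(1)$. By Lemma \ref{l:exclude}, $|\chi|>0.1$ if $|\beta|\le\frac13$. This settles the case $|\beta|\le d_1$.

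For $|\beta|\ge d_1$, it suffices by compactness to show that every limit $(\eps,\beta)$ of such points, as $R\to\infty$, belongs to $\mathcal G$. At such a limit, $\sin\eps\le g(|\beta|)<1$ and $\beta=\tau_1-\tau_2e^{-2i\eps}$. Therefore
\[
e^{i\eps}\beta=(\tau_1-\tau_2)\cos\eps+i(\tau_1+\tau_2)\sin\eps,\qquad\nu(\beta)\le(1-\tau_1)\cos^2\eps+\tau_2 .
\]
If $(\eps,\beta)\notin\mathcal G$, it follows that $\tau_1\cos^2\eps\le\tau_2\le\tau_1$. This gives
\[
|\beta|\le2\sin\eps,\qquad0\le\tan\chi\le\tfrac12\sin\eps .
\]
Then $|\beta|\le2g(|\beta|)$, so $|\beta|<\frac13$ and $|\chi|\le\frac1{12}$. This contradicts Lemma \ref{l:exclude}.

On a slightly smaller polydisc, Cauchy's estimates give
\[
\partial_\beta\Psi=k\Phi'\,(1+o(1)),\qquad\sigma\partial_\sigma\Psi=k\,(\Phi+o(1)).
\]
Moreover, $|\beta\Phi'|$ is comparable to $\vartheta_p$. After a further shrinking, $\Psi$ is injective in $\beta$, and its level curve through $p$ is a graph over $D_p$. Near this graph, $X$ is contained in it. Since $X$ has no isolated points, it contains the whole graph. Multiple eigenvalues are isolated, so a multiple eigenvalue on the graph would split into distinct eigenvalues at nearby $\sigma$. This is impossible, and the eigenvalue is simple. For small $\beta$,
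\[
|\sigma|\,|\nabla_\sigma g(|\beta|)|=\bigl(0.37+0.06\log(1/|\beta|)\bigr)\frac{|\Phi|+o(1)}{|\Phi'|},
\]
which tends to $0.24$ as $R\to\infty$ and $\beta\to0$. This proves \eqref{speed} if $d_1$ is small. In case (a), the graph is provided by Lemma \ref{l:large}.

It remains to bound $\Pi$. Fix $\sigma\in D_p$. By the quantization conditions, the eigenvalues with $|\beta-\beta_p|\le c|\beta_p|$ can be labelled by distinct integers so that $|\beta_i-\beta_j|\ge c|\beta_p||i-j|/R$. Apply Lemma \ref{l:min}(1) to $E$ in the variable $\beta/|\beta_p|$, using \eqref{Eupper} and \eqref{Elower}. At the eigenvalue on our graph, we obtain
\[
|\partial_\beta E|\ge e^{-CR}\prod_{n\ge1}\min(1,cn/R)^2\ge e^{-C'R}.
\]
Taking the residue in \eqref{Eupper} gives $\|\Pi\|\le e^{CR}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:avoid}]
Take $R=|\sigma|$ and, by symmetry, $\Re\sigma\ge0$. Recall that $\Im\sigma<\gamma$. Part (1) follows from Proposition \ref{p:free}. In part (2) we have $\sin\eps\ge g(d_0)$. By part (1), $|\beta|>d_0$ and the point is not a core point. Simplicity follows from Lemma \ref{l:large} if $|\beta|>2.2$, and from Proposition \ref{p:regular} otherwise.
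\end{proof}

\section{Contour deformation on the spectral curve}
\label{s:contour}

In this section we prove Theorem \ref{t:main}. The estimates are stated for the right half-plane and hold by symmetry in the left half-plane.

\subsection{The Wronskian on regular sheets}

\begin{lemma}\label{l:chain}
Let $p$ be regular, with $R\le|\sigma_p|\le\frac32R$, $0\le\eps_p\le\frac\pi2+\frac14$ and $|\beta_p|\ge d_0/2$. On the sheet through $p$, the maximum of $|W|$ over $\frac12D_p$ is at least $e^{-CR}$.
\end{lemma}

\begin{proof}
Follow the eigenvalue as $\eps$ increases with $|\sigma|$ fixed. Stop on reaching a core point or the ray $\arg\sigma=\frac14$. Until then the point is regular, provided that $|\beta|\ge d_0/10$. While $|\beta|\ge d_1/4$, the discs of Proposition \ref{p:regular} have radius at least $cR$. A bounded number of them covers this part of the path.

Suppose that the path starts at, or reaches, a point with $|\beta|=d\le d_1/4$. By \eqref{speed}, $g(|\beta|)-\sin\eps$ then decreases at a rate of at least $0.7$ with respect to $\eps$. The path stops before $\eps$ has increased by $g(d)/0.7$, and during this time $g(|\beta|)$ changes by at most $0.35\,g(d)$. Thus $|\beta|$ stays between $d/2$ and $2d$. The points remain regular, and again a bounded number of discs of comparable radii suffices.

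At the endpoint, $|W|\ge e^{-CR}$ by Proposition \ref{p:free} or Lemma \ref{l:anchor}. On all the discs, $|W|\le e^{CR}$ by Lemma \ref{l:upper}. A bounded number of applications of Lemma \ref{l:min}(1) carries the lower bound back to $\frac12D_p$.
\end{proof}

\subsection{Small separation constants near the cut}

The only points which are neither core points nor covered by Lemma \ref{l:chain} have $|\beta|<d_0$ and $\sin\eps<g(d_0)$. Put $\rho_0=Rg(d_0)$, which is comparable to $R^{1/4}\log R$.

\begin{lemma}\label{l:corner}
There is $R'\in[R,R+\rho_0]$ such that $X_R$ has no QNM and no multiple eigenvalue over $|\sigma|=R'$, and such that the following holds. Let $|\sigma|=R'$ and $0\le\eps\le\arcsin g(d_0)$. Then there is a holomorphic function $H_\sigma(\lambda)$ on $|\beta|\le10d_0$, with $\|H_\sigma\|_{\mathcal B}\le e^{CR}$, which agrees with $F(\sigma,\lambda)$ at all eigenvalues with $|\beta|\le d_0$. The same $R'$ can be used on both sides of the cut.
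\end{lemma}

\begin{proof}
Let $D_0$ be the disc with center $-iR$ and radius $4\rho_0$. On it, $|\sin\eps|\le4.2\,g(d_0)$. Hence every point of $X_R$ over $D_0$ with $|\beta|>d_1$ or $g(|\beta|)\ge1.4\,g(d_0)$ is regular. On a regular sheet with $|\beta|\le d_1$, the quantity $g(|\beta|)$ changes by less than $g(d_0)$ along a radius of $D_0$, by \eqref{speed}.

Consider the eigenvalues at the center with $|\beta|>d_1$ or $g(|\beta|)\ge2.4\,g(d_0)$. They extend to simple sheets over $D_0$, on which $|\beta|>d_0$. Denote the remaining eigenvalues of $X_R$ by $\lambda^1(\sigma),\dots,\lambda^n(\sigma)$, with multiplicity. Continuing back to the center shows that they satisfy $g(|\beta|)\le3.4\,g(d_0)$, and hence $|\beta|\le4d_0$, throughout $D_0$. By Lemma \ref{l:count}, $n=O(\rho_0)$. The product
\[
\mathcal D(\sigma)=\prod_{j=1}^nW_j(\sigma),\qquad W_j(\sigma)=W(\sigma,\lambda^j(\sigma)),
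\]
is holomorphic on $D_0$.

We claim that
\begin{equation}\label{smallW}
|W|\le e^{C\rho_0}\qquad\text{for }\sigma\in D_0,\ |\beta|\le10d_0 .
\end{equation}
Fix $\beta$, and consider the left half of the disc with center $-iR+20\rho_0$ and radius $R/10$. On its diameter $\sin\eps\ge g(10d_0)$, so Proposition \ref{p:free} gives $|W|\le e^{C\rho_0}$. On its arc, $|W|\le e^{CR}$. Seen from $D_0$, the arc has harmonic measure at most $C\rho_0/R$. This proves \eqref{smallW}.

At $\sigma=-iR+3.6\rho_0$ we have $\sin\eps\ge3.4\,g(d_0)$. Proposition \ref{p:free} gives $|W_j|\ge e^{-C\rho_0}$ there, for every $j$. By Lemma \ref{l:min}(1), $|\mathcal D|\ge e^{-Cn\rho_0}$ on $\frac12D_0$ outside discs of total radius $\rho_0/10$. Choose $R'$ so that the circle $|\sigma|=R'$ avoids these discs, their counterparts for the other side of the cut, and the finitely many QNMs and multiple eigenvalues. The arc in the statement lies in $\frac12D_0$. On it we define
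\[
H_\sigma(\lambda)=F(\sigma,\lambda)\Bigl(1-\prod_{j=1}^n\Bigl(1-\frac{W(\sigma,\lambda)}{W_j(\sigma)}\Bigr)\Bigr).
\]
This agrees with $F$ at each $\lambda^j$, and the bracket is divisible by $W(\sigma,\lambda)$. By \eqref{smallW} and Lemma \ref{l:upper},
\[
\|H_\sigma\|\le\|WF\|\,(2e^{C\rho_0})^n/|\mathcal D|\le e^{CR+Cn\rho_0}.
\]
Since $n\rho_0=O(R^{1/2}\log^2R)$, the lemma follows.
\end{proof}

\subsection{Construction of the contour}

Let $\Gamma$ be the arc of $|\sigma|=R'$ in the right half-plane which joins $-iR'$ to the point $\sigma_0$ on the line $\Im\sigma=\gamma$. We want to replace its lift to $X_R$ by a contour on which the integrand, summed over the appropriate sheets, has norm at most
\begin{equation}\label{goal}
C_NR^{-N}e^{T(\gamma-\Im\sigma)}\qquad\text{for every }N .
\end{equation}
At distance at least $cR$ from the line, a bound $e^{CR}$ implies \eqref{goal} as soon as $T>C/c$.

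We choose three families of discs in $X_R$. Each disc is centered at a regular point $p$ over $\Gamma$ and lies in the sheet over $\frac12D_p$. The choices depend on $W$ but not on $f$.

\emph{Discs on the line.} Let $p$ lie over $\sigma_0$ with $|\beta_p|\ge2.1$. The projection $\Pi$ is orthogonal for real $\sigma$ and is bounded by $e^{CR}$ on $D_p$. By the two constants theorem, $\|\Pi\|\le e^{C|\Im\sigma|}$ on $\frac12D_p$. By \eqref{line}, $\Pi F=\Pi U=O(R^{-\infty})$ on the horizontal diameter of $\frac12D_p$. Lemmas \ref{l:upper} and \ref{l:chain} allow us to apply Lemma \ref{l:min}(2) there, with $\phi=W$ and $H=\Pi WF$. We obtain a disc of radius comparable to $R$, on whose lower boundary $\Pi F$ satisfies \eqref{goal}.

\emph{Discs on the cut.} Let $p$ lie over $-iR'$ with $|\beta_p|\ge d_0/2$. By Lemmas \ref{l:chain} and \ref{l:min}(1), there is a disc of radius comparable to $R\vartheta_p$ on whose boundary $\|\Pi F\|\le e^{CR}$. We choose one radius which works for the continuations from both sides of the cut. If $\lambda_p=\lambda_\ell(-iR')$, we let $Y_{R,\ell}$ be $R'$ plus this radius. For all other $\ell\le L_R$ we put $Y_{R,\ell}=R'$.

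\emph{Remaining discs.} Consider a point $p$ over $\Gamma$ which is not a core point, has $|\beta_p|\ge d_0$, and lies in none of the previous discs. It is regular. By Proposition \ref{p:regular}, it has distance at least $cR\vartheta_p$ from the cut and at least $cR$ from the line. Otherwise its sheet would contain the center of a previous disc which covers $p$. By Lemmas \ref{l:chain} and \ref{l:min}(1), there is a disc around $p$, of radius comparable to $R\vartheta_p$ and less than half of these distances, on whose boundary $\|\Pi F\|\le e^{CR}$. These radii exceed $1$, and the lift of $\Gamma$ has length $O(R^2)$. So $O(R^2)$ such discs cover all these points.

For $\sigma\in\Gamma$, let $\mathcal U(\sigma)$ be the set of eigenvalues of $X_R$ which lie in none of the chosen discs. All other eigenvalues of $X_R$ are simple, with $\|\Pi\|\le e^{CR}$.

\begin{lemma}\label{l:arc}
For $T=T(M,a)$ large, $\sum_{\lambda\in\mathcal U(\sigma)}\Pi F(\sigma,\lambda)$ satisfies \eqref{goal} on $\Gamma$.
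\end{lemma}

\begin{proof}
If $\sin\eps<g(d_0)$, then $\mathcal U(\sigma)\subset\{|\beta|\le d_0\}$, and we apply Lemma \ref{l:calculus} to $H_\sigma$. Otherwise, let $d\le2.2$ be maximal with $g(d)\le\sin\eps$. Then $\mathcal U(\sigma)\subset\{|\beta|\le d\}$. By Proposition \ref{p:free} and Lemma \ref{l:upper}, $\|F\|\le e^{CR}$ on $|\beta|\le1.004\,d$, and we apply Lemma \ref{l:calculus} to $F$. In both cases the sum is bounded by $e^{CR}$, which suffices away from the line.

Now take a disc around $\sigma_0$ of radius $cR$, with $c$ small. Remove from $X_R$ the sheets which have $|\beta|\ge2.1$ at $\sigma_0$. By Proposition \ref{p:regular}, the remaining eigenvalues satisfy $|\beta|\le2.2$ on this disc. Over $\Gamma$, they form exactly the set $\mathcal U(\sigma)$. Their total projection $\Pi_0(\sigma)$ and the corresponding sum $\sum\Pi F$ are holomorphic on the disc. By Lemma \ref{l:calculus}, $\Pi_0$ is bounded by $e^{CR}$, and so is the sum for $\Im\sigma\le\gamma$.

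Since $\Pi_0$ is orthogonal for real $\sigma$, it is bounded on the line in the disc of half the radius. There the sum equals $\Pi_0U=O(R^{-\infty})$. The two constants theorem in the lower half-disc gives \eqref{goal} near $\sigma_0$.
\end{proof}

\subsection{Proof of the expansion}

\begin{proof}[Proof of Theorem \ref{t:main}]
We first discard the sheets $\ell>L_R$. By Proposition \ref{p:regular} at the scale $c_0\ell$ and the maximum principle, $\|\Pi_\ell\|\le e^{C\ell}$ on $|\sigma|\le c_0\ell$. Orthogonality on the real axis improves this to $\|\Pi_\ell\|\le e^{C|\Im\sigma|}$ on $|\sigma|\le c_0\ell/2$. The operator $A(\sigma)$ is a bounded perturbation of $A(0)$, whose spectral gaps grow linearly. Hence $1-\Pi_R=\sum_{\ell>L_R}\Pi_\ell$ in the strong sense \cite[Section V.4.5]{Kat}. For $\Im\sigma=\gamma$ and $|\sigma|\le2R$, we obtain
\[
\|(1-\Pi_R)U\|\le e^{C\gamma}\sum_{\ell>L_R}|\lambda_\ell|^{-n}\|A(\sigma)^nU\|\qquad\text{for all }n .
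\]
Together with \eqref{line}, this gives
\[
\wt u=\frac1{2\pi}\int_{\Im\sigma=\gamma,\ |\sigma|\le R'}e^{-i\sigma\tau}\,\Pi_RU\,d\sigma+O(R^{-\infty}e^{\gamma\tau}).
\]

Let $\mathcal X$ be the union of the part of $X_R$ over $|\sigma|<R'$ with all the discs chosen in the two half-planes. We intersect it with $\Im\sigma<\gamma$, cut it along the paths of Section \ref{s:main}, and remove a small neighborhood of $\sigma=0$. Let $\mathcal Q_R$ be the set of QNMs in $\mathcal X$. It is finite, and by Lemma \ref{l:low} it does not depend on the small neighborhood. It contains all QNMs of $X_R$ with $|\sigma|<R$ and is contained in $X_R\cap\{|\sigma|<2R\}$. This gives the stated properties of the sets $\mathcal Q_R$.

We apply the residue theorem to $e^{-i\sigma\tau}\Pi F\,d\sigma$ on $\mathcal X$. Over $|\sigma|<R'$, this means applying it to the sum over the sheets, which is a meromorphic function of $\sigma$. Near a multiple eigenvalue which is not a QNM, the sum over the colliding sheets is a Cauchy integral in $\lambda$ and is holomorphic. Over $|\sigma|>R'$ the eigenvalues in $\mathcal X$ are simple, and $\mathcal X$ is a Riemann surface with piecewise smooth boundary.

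The residues give $\wt\sum_{p\in\mathcal Q_R}u_p$. The boundary along the cut gives $\wt\sum_{\ell\le L_R}b_\ell^{Y_{R,\ell}}$. The boundary along the line gives the integral above, together with $O(R)$ additional segments on which $\Pi U=O(R^{-\infty})$.

The rest of the boundary consists of the uncovered parts of the lifted arcs and of parts of the boundaries of the discs. Its total length is polynomial in $R$. By the choice of the discs and Lemma \ref{l:arc}, the bound \eqref{goal} holds on it, with $T$ depending only on $M$ and $a$. For $\tau\ge T$ and $\Im\sigma\le\gamma$,
\[
|e^{-i\sigma\tau}|\,e^{T(\gamma-\Im\sigma)}\le e^{\gamma\tau}.
\]
This part therefore contributes $O(R^{-\infty}e^{\gamma\tau})$. We have proved \eqref{error} for $j=0$, uniformly in $x$ and in the $L^2$ norm in $\theta$.

The contours do not depend on $f$. Applying $\partial_t$ or $A(i\partial_t)$ to the remainder thus gives the remainder for the source $\partial_tf$ or $A(i\partial_t)f$. These sources satisfy the same hypotheses as $f$. Hence the estimate also holds for all time derivatives of the remainder and for their images under $A(0)$. Sobolev embedding on the sphere now gives \eqref{error}.
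\end{proof}

\end{document}
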